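\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem*{intromain}{Theorem \ref{thm:main}}
\newtheorem*{introcyclic}{Corollary \ref{cor:cyclic}}
\renewcommand{\theenumi}{\roman{enumi}}

\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\DD{\mathcal{D}}
\def\FF{\mathcal{F}}
\def\HH{\mathcal{H}}
\def\OO{\mathcal{O}}
\def\TT{\mathcal{T}}
\def\Db{\mathrm{D}^{\mathrm{b}}}
\def\lEnd{\mathcal{E}nd}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
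\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[The BMT inequality for complete intersections]{The Bayer--Macr\`i--Toda inequality for complete intersections in homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Tilt stability, Bogomolov--Gieseker inequalities, Homogeneous varieties, Frobenius}
\subjclass[2020]{14F08 (Primary); 14J30, 14J60, 14M17 (Secondary)}

\begin{abstract}
We prove the inequality conjectured by Bayer, Macr\`i and Toda, with no correction term, for every smooth threefold cut out of a projective homogeneous variety by divisors proportional to the polarization. This covers complete intersections in Grassmannians and ample divisors in abelian fourfolds. The main step is to pull an object back to a Frobenius thickening of the threefold and to push it forward to three-dimensional projective space. We also show that the inequality is inherited by cyclic covers whose branch divisor is proportional to the polarization.
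\end{abstract}

\maketitle

\section{Introduction}

The Bogomolov inequality bounds the second Chern character of a slope-semistable sheaf. A central question on threefolds is to find the right bound for the third Chern character. Bayer, Macr\`i and Toda conjectured such a bound for tilt-semistable objects in \cite{BMT14}. It is an equality for all powers of the polarization, and we call it the \emph{BMT inequality} (see Section \ref{sec:background} for the definitions).

The inequality holds on $\P^3$ \cite{Mac14}, on Fano threefolds of Picard rank one \cite{Sch14, Li19a}, on abelian threefolds \cite{MP16, BMS16}, and on further threefolds with nef tangent bundle \cite{BMSZ17, Kos20}. It fails on the blow-up of $\P^3$ in a point \cite{Sch17}. For a number of Calabi--Yau threefolds it has been proved in a restricted range of the parameters or with a correction term \cite{Li19b, Kos22, FKLR25}. Recently Li, Liu, Perry and Zhao \cite{LLPZ26} proved a version with a correction term on every smooth projective threefold (see also \cite{Ope26, Rek26}). These results leave open which threefolds satisfy the original inequality. We prove it for the following class.

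\begin{intromain}
Let $Z$ be a complex projective homogeneous variety of dimension $c+3$, and let $H$ be an ample divisor on $Z$. Let $X = D_1 \cap \dots \cap D_c$ be a smooth complete intersection threefold, where each $D_i$ is numerically a positive multiple of $H$. Then for all $B \in \NS(X)_{\Q}$, $\alpha > 0$ and $\beta \in \R$, every $\nu_{\alpha,\beta}$-semistable object $E$ on $X$ satisfies
\[
\alpha^2 \Delta(E) + 4 \big(H \cdot \ch_2^{B+\beta H}(E)\big)^2 - 6 \big(H^2 \cdot \ch_1^{B+\beta H}(E)\big) \ch_3^{B+\beta H}(E) \geq 0.
\]
\end{intromain}

Here $Z$ is any product of an abelian variety and a rational homogeneous variety. If $Z$ has Picard rank one, then the theorem applies to all smooth complete intersection threefolds in $Z$. Examples are the Calabi--Yau complete intersections in the Grassmannians $\mathrm{Gr}(2,5)$, $\mathrm{Gr}(2,6)$, $\mathrm{Gr}(2,7)$ and $\mathrm{Gr}(3,6)$. The case of $\mathrm{Gr}(2,6)$ is raised in the introduction of \cite{LM26}. Other examples are the bicubic in $\P^2 \times \P^2$, the tetraquadric in $(\P^1)^4$, and all smooth ample divisors in abelian fourfolds, each polarized by its normal bundle. The proof does not cover polarizations that are not proportional to the $D_i$.

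Part of the argument applies to an arbitrary threefold and produces further examples.

\begin{introcyclic}
Let $X$ be a smooth complex projective threefold such that the BMT inequality holds for $(X,H,B)$. Let $\tau\colon Y \to X$ be a cyclic cover branched along a smooth divisor that is numerically proportional to $H$. Then the BMT inequality holds for $(Y, \tau^*H, \tau^*B)$.
\end{introcyclic}

\subsection{Ingredients of the proof}

We deduce the inequality on $X$ from the inequality on $\P^3$ by a pushforward. Such pushforwards were used by Schmidt and Sung \cite{SS18} to bound Chern characters of rank two sheaves on surfaces in $\P^3$. They obtained the Bogomolov inequality for these sheaves in every characteristic, and Koseki \cite{Kos23} proved it in all ranks on smooth hypersurfaces.

The pushforward of a semistable object $N$ under a finite map $\tau$ is usually far from semistable. We measure its instability by a function $h^+_{\beta}$, which is a variant of the Chern degree functions of Lahoz and Rojas \cite{LR21}. On $\P^3$ the integral of $h^+_\beta$ over $\beta$ bounds the third Chern character. The function $h^+_{\beta}$ is subadditive in triangles, and a twist by a multiple of $H$ only translates it. Hence nothing is lost if $\tau^*\tau_*N$ is filtered by twists of $N$.

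A projection $X \to \P^3$ does not have this property. To get around this we reduce modulo $p$ and pull back by the $q$-th power Frobenius of $Z$. This replaces the equations $g_i = 0$ of $X$ by $g_i^q = 0$. The resulting scheme maps with bounded degree to a nilpotent thickening of $\P^3$, which does have the property. Homogeneity of $Z$ implies that stability is preserved along the way up to a bounded change of $\beta$, and this error disappears as $q \to \infty$.

Reduction modulo $p$ and the canonical filtration of \cite{Sun08} are also the basis of \cite{LLPZ26}, where they are applied to the Frobenius of $X$ itself. Earlier scaling arguments appear in \cite{BMS16, BMSZ17}. The link between homogeneity and semistability of Frobenius pullbacks goes back to \cite{MR83}. Controlling stability under a finite map $f$ by a filtration of $f^*f_*$ is an idea of \cite{Pol07, Li26}.

\subsection{Further motivation}

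By \cite[Section 8]{BMS16}, the BMT inequality gives Bridgeland stability conditions with the central charges proposed in \cite{BMT14} for all volumes. The absence of a correction term also matters for sharp bounds on the genus of curves, as in \cite{MS20}. For instance, the Castelnuovo bound in \cite{LLPZ26} differs from the conjectured one by a constant that comes from their correction term.

\subsection{Structure of the article}

Section \ref{sec:background} collects the known results that we use. In Section \ref{sec:covers} we bound the third Chern character on certain finite covers. Section \ref{sec:frobenius} contains the argument in positive characteristic. Theorem \ref{thm:main} and Corollary \ref{cor:cyclic} are proved in Section \ref{sec:main}.

\subsection*{Notation}

\begin{center}
\begin{tabular}{ r l }
$Y$ & projective scheme of dimension three over an algebraically closed field \\
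$\Db(Y)$ & bounded derived category of $\Coh(Y)$ \\
$\HH^i(E)$ & the $i$-th cohomology sheaf of $E \in \Db(Y)$ \\
$\HH^i_{\beta}(E)$ & the $i$-th cohomology object of $E$ with respect to $\Coh^{\beta}(Y)$ \\
$\ch^B(E)$ & the twisted Chern character $e^{-B} \cdot \ch(E)$ \\
$\equiv$ & numerical equivalence
\end{tabular}
\end{center}

\section{Background in stability}
\label{sec:background}

One of the schemes in the proof is not reduced, so we give the definitions in slightly more generality than usual.

\subsection{Slope stability}

Let $Y$ be a projective scheme of dimension three with an ample line bundle $\OO(1)$. We assume given a homomorphism
\[
v = v_0 + v_1 t + v_2 t^2 + v_3 t^3 \colon K_0(\Coh(Y)) \to \Q[t]/(t^4)
\]
with finitely generated image such that $v(G(1)) = e^t v(G)$. For a non-zero sheaf $G$ of dimension $k$ we require $v_i(G) = 0$ for $i < 3-k$ and $v_{3-k}(G) > 0$. If $Y$ is a smooth threefold with an ample divisor $H$ and a class $B \in \NS(Y)_{\Q}$, we always take $v_i = H^{3-i} \cdot \ch_i^B$. On $\P^3$ we take the hyperplane class and $B = 0$.

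For $\beta \in \R$ put $v^{\beta} = e^{-\beta t} v$. The \emph{slope} is $\mu = v_1/v_0$, with $\mu = +\infty$ if $v_0 = 0$, and the \emph{discriminant} is $\Delta = v_1^2 - 2v_0v_2$. Sheaves of dimension at most two are called torsion. Every sheaf has a Harder--Narasimhan (HN) filtration with respect to $\mu$. If $v_0 \neq 0$, then
\begin{equation}
\label{eq:v2}
2 v_2^{\beta} = v_0 (\mu - \beta)^2 - \Delta/v_0.
\end{equation}
We say that $Y$ \emph{satisfies the Bogomolov inequality} if $\Delta \geq 0$ for all slope-semistable torsion-free sheaves. This holds for smooth $Y$ in characteristic zero, and for $\P^3$ in every characteristic \cite{MR83, Lan04}.

\subsection{Tilt stability}

Let $\TT_{\beta}$ and $\FF_{\beta}$ consist of the sheaves whose HN slopes are all $> \beta$ and all $\leq \beta$, respectively. Tilting gives a bounded t-structure
\begin{align*}
\DD^{\leq 0}_{\beta} &= \{E : \HH^i(E) = 0 \text{ for } i > 0, \ \HH^0(E) \in \TT_{\beta}\}, \\
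\DD^{\geq 0}_{\beta} &= \{E : \HH^i(E) = 0 \text{ for } i < -1, \ \HH^{-1}(E) \in \FF_{\beta}\}
\end{align*}
with heart $\Coh^{\beta}(Y)$. As $\beta$ grows, $\DD^{\leq 0}_{\beta}$ shrinks and $\DD^{\geq 0}_{\beta}$ grows. For $\alpha > 0$ we put
\[
n_{\alpha,\beta} = v_2^{\beta} - \frac{\alpha^2}{2} v_0, \qquad f_{\alpha,\beta} = v_3^{\beta} - \frac{\alpha^2}{2} v_1^{\beta}, \qquad \nu_{\alpha,\beta} = \frac{n_{\alpha,\beta}}{v_1^{\beta}},
\]
where $\nu_{\alpha,\beta} = +\infty$ if $v_1^{\beta} = 0$. Note that
\begin{equation}
\label{eq:shift}
\frac{\partial f_{\alpha,\beta}}{\partial \beta} = -n_{\alpha,\beta}, \qquad n_{\alpha,\beta'} = n_{\alpha,\beta} - (\beta' - \beta) v_1^{(\beta+\beta')/2}.
\end{equation}
An object $E \in \Coh^{\beta}(Y)$ is \emph{$\nu_{\alpha,\beta}$-(semi)stable} if $\nu_{\alpha,\beta}(A) < (\leq)\, \nu_{\alpha,\beta}(E/A)$ for all subobjects $0 \neq A \subsetneq E$.

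The next theorem is contained in \cite[Section 3 and Appendix B]{BMS16}. For positive characteristic see \cite[Section 2]{MS20} and \cite[Section 9]{LM26}. Part (iii) expresses that the largest and smallest phase of an object vary continuously.

\begin{thm}
\label{thm:tilt}
Let $Y$ be a smooth threefold that satisfies the Bogomolov inequality.
\begin{enumerate}
\item HN filtrations with respect to $\nu_{\alpha,\beta}$ exist. Semistable objects have $\Delta \geq 0$, and those of finite slope have finite Jordan--H\"older filtrations.
\item Being stable of finite slope is an open condition on $(\alpha,\beta)$.
\item Call $E$ \emph{strictly positive} if $E \in \DD^{\leq 0}_{\beta}$ and all HN factors of $\HH^0_{\beta}(E)$ have $\nu_{\alpha,\beta} > 0$. Call $E$ \emph{strictly negative} if $E \in \DD^{\geq 0}_{\beta}$ and all these factors have $\nu_{\alpha,\beta} < 0$. Both are open conditions on $(\alpha,\beta)$. Being semistable of slope zero is a closed condition.
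\end{enumerate}
\end{thm}

We also need that tilt stability is open in families of mixed characteristic. This is part of \cite[Proposition 25.3]{BLMNPS21}. See \cite[Section 9]{LM26} for twisted Chern characters.

\begin{thm}
\label{thm:families}
Let $S$ be an integral affine scheme that is smooth over $\Z$. Let $\mathcal{Y} \to S$ be a smooth projective family of threefolds with a relatively ample divisor $H$ and a $\Q$-divisor $B$. Assume that all geometric fibers satisfy the Bogomolov inequality. Let $\alpha > 0$ and $\beta$ be rational. If a perfect complex on $\mathcal{Y}$ is $\nu_{\alpha,\beta}$-stable of finite slope on the geometric generic fiber, then it is $\nu_{\alpha,\beta}$-semistable on all geometric fibers over a non-empty open subset of $S$.
\end{thm}

\subsection{The third Chern character}

Let $Y$ be a smooth threefold that satisfies the Bogomolov inequality. The \emph{BMT inequality} is the statement that
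\[
\alpha^2 \Delta(E) + 4 v_2^{\beta}(E)^2 - 6 v_1^{\beta}(E) v_3^{\beta}(E) \geq 0
\]
for all $\alpha > 0$, $\beta \in \R$ and all $\nu_{\alpha,\beta}$-semistable $E$. By \cite[Theorem 4.2]{BMS16}, whose proof does not depend on $B$, it is equivalent to its special case $\nu_{\alpha,\beta}(E) = 0$. In that case it reads $v_3^{\beta}(E) \leq \frac{\alpha^2}{6} v_1^{\beta}(E)$. In particular it implies the following weaker condition.

\begin{defn}
We say that $Y$ satisfies $(W_{\alpha})$ if $f_{\alpha,\beta}(E) \leq 0$ for every $\beta \in \R$ and every $\nu_{\alpha,\beta}$-semistable object $E$ of slope zero.
\end{defn}

\begin{thm}[\cite{Mac14}]
\label{thm:p3}
The BMT inequality holds on $\P^3$ over any algebraically closed field.
\end{thm}

That Macr\`i's proof works in every characteristic is recorded in \cite[Section 1]{MS20}. The next lemma is the reduction to small $\alpha$ from \cite{Mac14} and \cite[Section 5]{BMS16}. We include the argument in the form that we need.

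\begin{lem}
\label{lem:small_alpha}
If $Y$ satisfies $(W_{\alpha})$ for all $\alpha > 0$, then it satisfies the BMT inequality.
\end{lem}

\begin{proof}
Let $E$ be semistable of slope zero at $(\alpha_0,\beta_0)$. We show $\varphi = v_3^{\beta}(E) - \frac{\alpha^2}{6} v_1^{\beta}(E) \leq 0$ at this point by induction on $\Delta(E)$, which lies in a discrete subset of $\R_{\geq 0}$. Move along the curve $n_{\alpha,\beta}(E) = 0$, parametrized by $\alpha$. On it we have
\begin{equation}
\label{eq:hyperbola}
\Delta(E) = \big(v_1^{\beta}(E) - \alpha v_0(E)\big)\big(v_1^{\beta}(E) + \alpha v_0(E)\big)
\end{equation}
and $d\varphi/d(\alpha^2) = -\Delta(E)/(6 v_1^{\beta}(E)) \leq 0$. If $E$ stays semistable for all $\alpha \in (0,\alpha_0]$, then $(W_{\alpha})$ gives $\varphi(\alpha_0) \leq \varphi(\alpha) \leq \frac{\alpha^2}{3} v_1^{\beta}(E)$, which tends to zero with $\alpha$.

Otherwise, let $\alpha_1 > 0$ be minimal such that $E$ is semistable on $[\alpha_1,\alpha_0]$. By openness of stability, the classes $(v_0,v_1,v_2)$ of its Jordan--H\"older factors at $\alpha_1$ are not all proportional. The two terms in the product \eqref{eq:hyperbola} are additive, and they are non-negative on each Jordan--H\"older factor. So each factor has smaller discriminant than $E$. By induction $\varphi(\alpha_0) \leq \varphi(\alpha_1) \leq 0$.
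\end{proof}

\subsection{Frobenius}

Let $Z$ be a smooth variety of dimension $d$ over a perfect field of characteristic $p$, and let $F_p$ be its absolute Frobenius. The functor $F_p^*$ has the right adjoint $F_{p*}$ and the left adjoint $F_{p!} = F_{p*}(- \otimes \omega_Z^{1-p})$. For a vector bundle $V$, let $T^j(V)$ be the degree $j$ part of the quotient of $\Sym V$ by the $p$-th powers of all local sections of $V$. Differentiation and multiplication give isomorphisms
\[
T^j(\Omega_Z)^{\vee} \cong T^j(T_Z), \qquad T^j(\Omega_Z) \otimes \omega_Z^{1-p} \cong T^{d(p-1)-j}(T_Z).
\]
The powers of the ideal of the diagonal in the fiber product $Z \times_{F_p} Z$ have the locally free quotients $T^j(\Omega_Z)$. This gives the canonical filtration (see \cite[Section 3]{Sun08}).

\begin{lem}
\label{lem:canonical}
The functors $F_p^*F_{p!}$ and $F_p^*F_{p*}$ on $\Coh(Z)$ have finite filtrations by exact subfunctors. The quotients are $- \otimes T^j(T_Z)$ and $- \otimes T^j(T_Z)^{\vee}$, respectively, for $0 \leq j \leq d(p-1)$.
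\end{lem}

\section{A Chern character bound for finite covers}
\label{sec:covers}

In this section all schemes are assumed to satisfy the Bogomolov inequality. We fix $\alpha > 0$ and write $n_{\beta}$ and $f_{\beta}$ for $n_{\alpha,\beta}$ and $f_{\alpha,\beta}$.

\begin{defn}
Let $E \in \Db(Y)$. A \emph{cut} of $E$ at $\beta$ is a distinguished triangle $A \to E \to Q$ with $A \in \DD^{\leq 0}_{\beta}$ and $Q \in \DD^{\geq 0}_{\beta}$. Taking suprema over all cuts, we define
\[
h^+_{\beta}(E) = \sup n_{\beta}(A), \qquad h^-_{\beta}(E) = \sup \big(-n_{\beta}(Q)\big) = h^+_{\beta}(E) - n_{\beta}(E).
\]
We call $E$ \emph{$\beta$-positive} if $E \in \DD^{\leq 0}_{\beta}$ and $h^-_{\beta}(E) = 0$. We call $E$ \emph{$\beta$-negative} if $E \in \DD^{\geq 0}_{\beta}$ and $h^+_{\beta}(E) = 0$.
\end{defn}

Cuts correspond to subobjects of $\HH^0_{\beta}(E)$, so that
\begin{equation}
\label{eq:h}
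h^+_{\beta}(E) = \sum_{i<0} (-1)^i n_{\beta}\big(\HH^i_{\beta}(E)\big) + \sup_{A \subset \HH^0_{\beta}(E)} n_{\beta}(A).
\end{equation}
Thus $E \in \DD^{\geq 0}_{\beta}$ is $\beta$-negative if and only if all subobjects of $\HH^0_{\beta}(E)$ have $n_{\beta} \leq 0$. Likewise, $E \in \DD^{\leq 0}_{\beta}$ is $\beta$-positive if and only if all quotients of $\HH^0_{\beta}(E)$ have $n_{\beta} \geq 0$. By \eqref{eq:v2}, an object of $\Coh^{\beta}(Y)$ with $v_1^{\beta} = 0$ has $n_{\beta} \geq 0$, with equality only for sheaves of finite length. Hence a semistable object of slope zero is both $\beta$-positive and $\beta$-negative. It receives no non-zero morphism from a sheaf of dimension at most one.

The rest of the section proves the following bound.

\begin{prop}
\label{prop:cover}
Let $\tau \colon Y \to Y_0$ be finite, flat and surjective, where $Y_0$ is smooth and satisfies $(W_{\alpha})$. Assume the following.
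\begin{enumerate}
\item There is $m > 0$ with $v \circ \tau^* = m v$, and $\tau^*$ preserves slope-semistability of torsion-free sheaves.
\item There are autoequivalences $\Theta_1, \dots, \Theta_l$ of $\Coh(Y)$ and numbers $s_k$ with $v \circ \Theta_k = v^{s_k}$ such that the functor $\tau^*\tau_*$ has a filtration with quotients $\Theta_1, \dots, \Theta_l$.
\end{enumerate}
Let $\beta_- \leq \beta_+$, and let $N \in \Coh^{\beta_-}(Y)$ be $\beta_-$-positive and $\beta_+$-negative. If $\Hom(G,N) = 0$ for all sheaves $G$ of finite length, then
\[
f_{\beta_-}(N) \leq (\beta_+ - \beta_-)\, n_{\beta_-}(N).
\]
\end{prop}

\begin{lem}
\label{lem:subadditive}
For a distinguished triangle $E' \to E \to E''$ we have $h^{\pm}_{\beta}(E) \leq h^{\pm}_{\beta}(E') + h^{\pm}_{\beta}(E'')$. In particular, $\beta$-positive objects are closed under extensions, and so are $\beta$-negative objects. Moreover, $h^{\pm}_{\beta}$ is always finite.
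\end{lem}

\begin{proof}
Let $I$ be the image of $\HH^{-1}_{\beta}(E'') \to \HH^0_{\beta}(E')$. The long exact sequence gives
\[
\sum_{i<0} (-1)^i \big([\HH^i_{\beta}(E')] + [\HH^i_{\beta}(E'')] - [\HH^i_{\beta}(E)]\big) = -[I].
\]
For $A \subset \HH^0_{\beta}(E)$, let $A'$ be its preimage in $\HH^0_{\beta}(E')$ and $A''$ its image in $\HH^0_{\beta}(E'')$. Then $[A'] + [A''] = [A] + [I]$, and subadditivity follows from \eqref{eq:h}.

It is now enough to prove finiteness for $G \in \TT_{\beta}$, and for $G[1]$ with $G \in \FF_{\beta}$. Let $\varepsilon$ be the smallest positive value of $v_0$. By \eqref{eq:v2}, applied to the HN factors, a torsion-free sheaf in $\TT_{\beta}$ or in $\FF_{\beta}$ has $n_{\beta} \leq (v_1^{\beta})^2/(2\varepsilon)$. A quotient of $G[1]$ has the form $Q[1]$ with $Q \in \FF_{\beta}$ and $|v_1^{\beta}(Q)| \leq |v_1^{\beta}(G)|$. So $h^-_{\beta}(G[1])$ is finite.

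A subobject $A$ of $G \in \TT_{\beta}$ is a sheaf with $v_1^{\beta}(A) \leq v_1^{\beta}(G)$. This bounds $n_{\beta}$ on its torsion-free quotient. The kernel of the map of sheaves $A \to G$ lies in $\FF_{\beta}$, so the torsion of $A$ injects into the torsion of $G$. Filter the latter by sheaves $G_i$ that are torsion-free of rank one on integral subschemes. Then each of its subsheaves has $n_{\beta} \leq \sum_i \max\{0, n_{\beta}(G_i)\}$.
\end{proof}

Since $\alpha > 0$, there is some room in the choice of the t-structure.

\begin{lem}
\label{lem:wide}
Let $A \in \DD^{\leq 0}_{\beta-\alpha}$ and $Q \in \DD^{\geq 0}_{\beta+\alpha}$.
\begin{enumerate}
\item The object $A[1]$ is $\beta$-positive, and $Q[-1]$ is $\beta$-negative.
\item If $A \to E \to Q$ is a distinguished triangle, then $n_{\beta}(A) \leq h^+_{\beta}(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:v2}, a sheaf with all HN slopes in $[\beta-\alpha, \beta+\alpha]$ has $n_{\beta} \leq 0$.

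(i) We have $\HH^0_{\beta}(A[1]) = G[1]$, where $G$ is the largest quotient of $\HH^0(A)$ in $\FF_{\beta}$. A quotient of $G[1]$ in $\Coh^{\beta}(Y)$ has the form $G'[1]$, where $G' \in \FF_{\beta}$ and the cokernel of $G \to G'$ lies in $\TT_{\beta}$. So the HN slopes of $G'$ lie in $(\beta-\alpha,\beta]$, and $n_{\beta}(G'[1]) \geq 0$. A subobject of $\HH^0_{\beta}(Q[-1])$ is a sheaf in $\TT_{\beta}$ that maps to $\HH^{-1}(Q)$ with kernel in $\FF_{\beta}$. Its HN slopes lie in $(\beta,\beta+\alpha]$, so it has $n_{\beta} \leq 0$.

(ii) The morphism $A \to G$ defines a cut of $A$, and $n_{\beta}(G) \leq 0$. Hence
\[
n_{\beta}(A) \leq h^+_{\beta}(A) \leq h^+_{\beta}(Q[-1]) + h^+_{\beta}(E) = h^+_{\beta}(E). \qedhere
\]
\end{proof}

\begin{lem}
\label{lem:monotone}
Let $\beta < \beta'$. If $E \in \DD^{\geq 0}_{\beta}$, then $h^+_{\beta'}(E) \leq h^+_{\beta}(E)$. If $E \in \DD^{\leq 0}_{\beta'}$, then $h^-_{\beta}(E) \leq h^-_{\beta'}(E)$. In particular, $\beta$-negative objects are $\beta'$-negative, and $\beta'$-positive objects are $\beta$-positive.
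\end{lem}

\begin{proof}
We may assume $\beta' - \beta \leq \alpha$. Put $\gamma = (\beta+\beta')/2$. In the first case let $A$ be a subobject of $\HH^0_{\beta'}(E)$, and in the second case let $Q$ be a quotient of $\HH^0_{\beta}(E)$. Lemma \ref{lem:wide} (ii) and \eqref{eq:shift} give
\begin{equation}
\label{eq:monotone}
n_{\beta'}(A) \leq h^+_{\beta}(E) - (\beta'-\beta) v_1^{\gamma}(A), \qquad -n_{\beta}(Q) \leq h^-_{\beta'}(E) - (\beta'-\beta) v_1^{\gamma}(Q).
\end{equation}
Both $A$ and $Q$ have $\HH^{-1}$ in $\FF_{\beta}$ and $\HH^0$ in $\TT_{\beta'}$. So they have $v_1^{\gamma} \geq 0$, with equality only for sheaves of dimension at most one.
\end{proof}

The next lemma extends $(W_{\alpha})$ to unstable objects.

\begin{lem}
\label{lem:integral}
Let $Y_0$ be smooth and satisfy $(W_{\alpha})$. Let $W \in \Db(Y_0)$ be $\beta$-positive for $\beta \ll 0$ and $\beta$-negative for $\beta \gg 0$. Assume $\Hom(G,W) = 0$ for all sheaves $G$ of finite length. Then for $\beta \ll 0$ we have
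\[
f_{\beta}(W) \leq \int_{\beta}^{\infty} h^+_{\gamma}(W) \, d\gamma.
\]
\end{lem}

\begin{proof}
The HN filtration of $\HH^0_{\beta}(W)$ gives a unique filtration of $W$ with three factors $A_{\beta}$, $S_{\beta}$, $Q_{\beta}$. Here $A_{\beta}$ is strictly positive, $S_{\beta}$ is zero or semistable of slope zero, and $Q_{\beta}$ is strictly negative. By \eqref{eq:h} we have $h^+_{\beta}(W) = n_{\beta}(A_{\beta})$.

Fix $\beta_0$. By Theorem \ref{thm:tilt} (iii), $A_{\beta_0}$ stays strictly positive and $Q_{\beta_0}$ stays strictly negative near $\beta_0$. Apply \eqref{eq:monotone} to $S_{\beta_0}$. For $\beta$ slightly larger than $\beta_0$, every non-zero subobject of $\HH^0_{\beta}(S_{\beta_0})$ has $n_{\beta} < 0$, so $S_{\beta_0}$ is strictly negative. For $\beta$ slightly smaller, every non-zero quotient has $n_{\beta} > 0$ or infinite slope, so $S_{\beta_0}$ is strictly positive. Hence $A_{\beta} = A_{\beta_0}$ just to the right of $\beta_0$, and $A_{\beta}$ is an extension of $S_{\beta_0}$ by $A_{\beta_0}$ just to the left. On both sides $S_{\beta} = 0$.

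It follows that $\phi(\beta) = f_{\beta}(A_{\beta})$ is piecewise polynomial with a locally finite set of break points. By \eqref{eq:shift} its derivative is $-h^+_{\beta}(W)$. When $\beta$ decreases through a break point $\beta_0$, the function $\phi$ changes by $f_{\beta_0}(S_{\beta_0})$, and this is at most zero by $(W_{\alpha})$. Therefore, for $\beta < \beta'$,
\[
\phi(\beta) \leq \phi(\beta') + \int_{\beta}^{\beta'} h^+_{\gamma}(W) \, d\gamma.
\]

For $\beta' \gg 0$ the object $A_{\beta'}$ lies in $\Coh^{\beta'}(Y_0)$, is strictly positive, and has $n_{\beta'} = 0$. So it is a sheaf of finite length, and it vanishes by assumption. For $\beta \ll 0$ we apply \eqref{eq:monotone} to $W$ and find that $W$ is strictly positive. So $A_{\beta} = W$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Let $W = \tau_*N$. By (i), the functor $\tau^*$ is t-exact for every $\beta$. It also detects zero objects. Pulling back cuts, and using (ii) and Lemma \ref{lem:subadditive}, we get
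\begin{equation}
\label{eq:push}
m\, h^{\pm}_{\beta}(W) \leq h^{\pm}_{\beta}(\tau^*W) \leq \sum_k h^{\pm}_{\beta}(\Theta_k N) = \sum_k h^{\pm}_{\beta+s_k}(N).
\end{equation}
By Lemma \ref{lem:monotone}, the object $\tau^*W$ is $\beta$-positive for $\beta \ll 0$ and $\beta$-negative for $\beta \gg 0$. Hence the same holds for $W$. For $G$ of finite length we have $\Hom(G,W) = \Hom(\tau^*G,N) = 0$. So Lemma \ref{lem:integral} applies to $W$.

Define $g(\gamma)$ to be $n_{\gamma}(N)$ for $\gamma \leq \beta_-$, to be $n_{\beta_-}(N)$ for $\beta_- < \gamma \leq \beta_+$, and to be zero for $\gamma > \beta_+$. Lemma \ref{lem:monotone} shows $h^+_{\gamma}(N) \leq g(\gamma)$. By \eqref{eq:shift}, for every $\beta \leq \beta_-$ we have
\[
\int_{\beta}^{\infty} g(\gamma) \, d\gamma - f_{\beta}(N) = (\beta_+ - \beta_-)\, n_{\beta_-}(N) - f_{\beta_-}(N) =: \delta.
\]
For $\beta \ll 0$, Lemma \ref{lem:integral} and \eqref{eq:push} give
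\[
\sum_k f_{\beta+s_k}(N) = m f_{\beta}(W) \leq \sum_k \int_{\beta+s_k}^{\infty} g(\gamma) \, d\gamma.
\]
This says $l \delta \geq 0$.
\end{proof}

\section{Frobenius thickenings of complete intersections}
\label{sec:frobenius}

In this section the ground field is $\overline{\F}_p$. Let $Z$ be a smooth projective variety of dimension $c+3$ with an ample divisor $H$ and a class $B \in \NS(Z)_{\Q}$. Let $X = D_1 \cap \dots \cap D_c$ be a smooth complete intersection threefold with $D_i \equiv r_i H$ and $r_i > 0$. We assume that $T_Z$ is globally generated and fix an exact sequence
\begin{equation}
\label{eq:tangent}
0 \to K \to \OO_Z^{\oplus r} \to T_Z \to 0.
\end{equation}
We also fix a line bundle $M \equiv \kappa H$ such that $M$ and $K \otimes M$ are globally generated. We will prove two statements.

\begin{prop}
\label{prop:bogomolov}
The threefold $X$ satisfies the Bogomolov inequality.
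\end{prop}

\begin{prop}
\label{prop:charp}
Let $\alpha_0 > \kappa/p$ and $\beta_0$ be rational. If $E \in \Coh^{\beta_0}(X)$ is $\nu_{\alpha_0,\beta_0}$-semistable of slope zero, then $f_{\alpha_0,\beta_0}(E) \leq 0$.
\end{prop}

\begin{lem}
\label{lem:reduction}
In both propositions we may assume that $\OO(1) = \OO(H)$ is very ample, and that there is a power $e$ of $p$ with $\OO(eD_i) \cong \OO(d_i)$ and $M^{e} \cong \OO(e\kappa)$, where $d_i = e r_i$ and $e\kappa$ are integers.
\end{lem}

\begin{proof}
Let $H_0$ be an ample divisor whose numerical class is the primitive integral class on the ray of $H$. Each of the line bundles $\OO(D_i)$ and $M$ differs from a power of $\OO(H_0)$ by a numerically trivial line bundle. Over $\overline{\F}_p$ such a line bundle is torsion.

A line bundle $\eta$ of order prime to $p$ becomes trivial on a connected cyclic \'etale cover $\rho$ of $Z$. The hypotheses of this section pull back with the same $\kappa$. We also write $\rho$ for the induced cover of $X$. The functor $\rho^*$ preserves slope-semistability, so Proposition \ref{prop:bogomolov} descends along $\rho$. Moreover, $\rho^*$ and its two-sided adjoint $\rho_*$ are t-exact for every $\beta$, and $\rho_*$ preserves $v$. Since $\rho_*\rho^*E = \bigoplus_j E \otimes \eta^j$ is semistable of slope zero, so is $\rho^*E$. Hence Proposition \ref{prop:charp} descends as well.

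So we may assume that the orders of these torsion line bundles divide a power $e$ of $p$ for which $eH_0$ is very ample. Multiplying $H$ by a positive number divides $\alpha_0$, $\beta_0$ and $\kappa$ by that number and does not change the statements. We replace $H$ by $eH_0$.
\end{proof}

Let $g_i$ be an equation of $D_i$, and choose sections $x_0, \dots, x_3$ of $\OO_Z(1)$ with no common zero on $X$. Together with $y_i = g_i^e$ they define a finite surjective morphism
\[
\psi \colon Z \to \P(1,1,1,1,d_1,\dots,d_c).
\]
The open subset $P$ of the target where some $x_j$ is non-zero is the total space of $\bigoplus_i \OO_{\P^3}(d_i)$. It is smooth, so $\psi$ is flat over $P$.

Let $q$ be a power of $p$ that is divisible by $pe$, and let $F \colon Z \to Z$ be the absolute $q$-th power Frobenius. Define $T \subset P$ by the equations $y_i^{q/e} = 0$, and define $X_q \subset Z$ by the equations $g_i^q = 0$. Then $X_q = F^{-1}(X) = \psi^{-1}(T)$, and we have finite flat morphisms
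\[
X \xleftarrow{\ F\ } X_q \xrightarrow{\ \psi\ } T \xrightarrow{\ \tau\ } \P^3.
\]
Note that $\tau_*\OO_T = \bigoplus_u \OO(-s_u)$, where $u$ runs through $\{0,\dots,q/e-1\}^c$ and $s_u = \sum_i u_i d_i$. On $T$ we use the homomorphism
\[
v(N) = \frac{\ch(\tau_*N)}{\ch(\tau_*\OO_T)} \in \Q[t]/(t^4),
\]
where $t$ is the hyperplane class of $\P^3$.

\begin{lem}
\label{lem:thickening}
The morphism $\tau \colon T \to \P^3$ satisfies (i) and (ii) of Proposition \ref{prop:cover}, and $T$ satisfies the Bogomolov inequality.
\end{lem}

\begin{proof}
The projection formula gives $v \circ \tau^* = \ch$. Let $\bar{s}$ be the average of the $s_u$, so that $\mu(N) = \mu(\tau_*N) + \bar{s}$. Let $G$ be a slope-semistable torsion-free sheaf on $\P^3$, and let $N \subset \tau^*G$ be a non-zero subsheaf. Order the monomials $y^u$ lexicographically. Taking lowest terms gives a filtration of $\tau_*N$ with quotients $G_u(-s_u)$, where $G_u \subset G$. Since $N$ is closed under multiplication by the $y_i$, the sheaves $G_u$ increase with each coordinate of $u$. Hence the average of the $s_u$, weighted by the ranks of the $G_u$, is at least $\bar{s}$. This shows $\mu(N) \leq \mu(G)$ and proves (i).

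Let $y_i'$ be the coordinates on the second factor of $T \times_{\P^3} T$, and put $z_i = y_i' - y_i$. Since $q/e$ is a power of $p$, this fiber product is defined over either factor by $z_i^{q/e} = 0$. Filtering by the monomials $z^u$ shows that $\tau^*\tau_*N$ has a functorial filtration with quotients $N(-s_u)$. This proves (ii).

Finally, let $N$ be a slope-semistable torsion-free sheaf on $T$ of slope $\mu$. Let $a_i$ and $\mu_i$ be the ranks and slopes of the HN factors of $\tau_*N$. The part of $\tau_*N$ with slopes $> \beta$ pulls back to a subsheaf of $\tau^*\tau_*N$. Its value $v_1^{\beta}$ is bounded by means of the filtration above, which gives
\[
\sum_i a_i \max\{\mu_i - \beta, 0\} \leq v_0(N) \sum_u \max\{\mu - s_u - \beta, 0\}
\]
for every $\beta$. Integrate from some $\beta \ll 0$ to infinity, and use the Bogomolov inequality on $\P^3$. We get
\[
\sum_u 2 v_2^{\beta+s_u}(N) = 2 v_2^{\beta}(\tau_*N) \leq \sum_i a_i (\mu_i - \beta)^2 \leq v_0(N) \sum_u (\mu - s_u - \beta)^2.
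\]
By \eqref{eq:v2} this means $\Delta(N) \geq 0$.
\end{proof}

For a vector bundle $U$ on $Z$ we consider the exact functor
\[
\Phi = \psi_*(U \otimes F^*(-)) \colon \Coh(X) \to \Coh(T).
\]
The purpose of $U$ is to account for $B$ and for the Todd class of $Z$.

\begin{lem}
\label{lem:chern}
For infinitely many $q$ we can choose $U$ such that $\lEnd(U)$ does not depend on $q$ and, for all $A \in \Db(X)$,
\[
v_0(\Phi A) = \lambda v_0(A), \qquad v_1(\Phi A) = \lambda q v_1(A), \qquad v_2(\Phi A) = \lambda \big(q^2 v_2(A) + \sigma v_0(A)\big).
\]
Here $\lambda > 0$ and $\sigma$ are rational numbers that do not depend on $q$ or $A$. For fixed $A$ we have $v_3(\Phi A) = \lambda q^3 v_3(A) + O(q)$.
\end{lem}

\begin{proof}
Let $\iota \colon X \to Z$ be the inclusion and $\pi \colon X \to \P^3$ the projection. By Grothendieck--Riemann--Roch, $\ch(\iota_*A) = \iota_*\ch(A) \cdot \prod_i (1 - \exp(-r_iH))/(r_iH)$. Since $F^*$ multiplies $\ch_j$ by $q^j$, we get
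\[
\ch(F^*\iota_*A) = \iota_*\Big(\sum_j q^j \ch_j(A)\Big) \cdot \prod_i \frac{1 - \exp(-q r_i H)}{r_i H}.
\]
On the other hand, $\ch(\tau_*\OO_T) = \prod_i (1 - \exp(-q r_i t))/(1 - \exp(-d_i t))$. We compute the Hilbert polynomial of $\Phi A$ by Riemann--Roch on $Z$ and on $\P^3$. Comparing the results gives
\[
v(\Phi A) = \pi_*\Big(\sum_j q^j \ch_j(A) \cdot \ch(U) \cdot \theta\Big), \qquad \theta = \td(Z) \Big(\frac{1 - \exp(-H)}{H}\Big)^4 \prod_i \frac{1 - \exp(-d_iH)}{r_iH}.
\]
The class $\theta$ does not depend on $q$, and $\theta_0 > 0$.

Choose $\ell > 0$ and line bundles $L \equiv \ell B$ and $L' \equiv \ell \theta_1/\theta_0$. Fix $j$ such that infinitely many of our $q$ have the form $q = \ell k + j$. For those $q$ put
\[
U = L^{-k} \otimes \big(\OO_Z^{\oplus (\ell-1)} \oplus (L^{-j} \otimes L'^{-1})\big).
\]
Then $\ch(U) \cdot \theta = \exp(-qB) \cdot \theta'$, where $\theta'$ does not depend on $q$ and $\theta'_1 = 0$. The claim follows with $\lambda = \theta'_0$ and $\sigma = (H \cdot \theta'_2)/(\lambda H^3)$, where the intersection numbers are taken on $X$.
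\end{proof}

From now on $q$ and $U$ are as in this lemma. The functor $\Phi$ has the left and right adjoints
\[
\Psi = F_!(U^{\vee} \otimes \psi^*(-)), \qquad \Psi' = F_*(U^{\vee} \otimes \psi^!(-)),
\]
where $F_! = F_*(- \otimes \omega_Z^{1-q})$. All three functors are exact, so they are adjoint on the derived categories as well. The next lemma is the only place where we use \eqref{eq:tangent}.

\begin{lem}
\label{lem:adjoint}
There are vector bundles $R_j$ on $T$ such that $\Phi\Psi$ and $\Phi\Psi'$ have finite filtrations with quotients $- \otimes R_j$ and $- \otimes R_j^{\vee}$, respectively. They fit into exact sequences
\begin{equation}
\label{eq:R}
0 \to K_j \to \OO_T(-b)^{\oplus a_j} \to R_j \to 0,
\end{equation}
where $K_j(w)$ is an extension of two globally generated vector bundles. The integer $b > 0$ does not depend on $q$, and $w = \kappa q/p + O(1)$.
\end{lem}

\begin{proof}
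Write $q = p^k$. By Lemma \ref{lem:canonical} and induction on $k$, the functors $F^*F_!$ and $F^*F_*$ have filtrations with quotients $- \otimes V_j$ and $- \otimes V_j^{\vee}$. Here $j = (j_0,\dots,j_{k-1})$ and
\[
V_j = \bigotimes_{i=0}^{k-1} (F_p^i)^* T^{j_i}(T_Z).
\]
By the projection formula and duality for $\psi$, the first claim holds with $R_j = \psi_*(\lEnd(U) \otimes V_j)|_T$.

The kernel of $\Sym(\OO_Z^{\oplus r}) \to \bigoplus_l T^l(T_Z)$ is the ideal generated by $K$ and by the $p$-th powers of the basis vectors. In each degree it is a quotient of a direct sum of copies of $K$ and $\OO_Z$, so it becomes globally generated after tensoring with $M$. Taking Frobenius pullbacks and tensor products, we obtain exact sequences
\[
0 \to V_j' \to \OO_Z^{\oplus a'_j} \to V_j \to 0
\]
such that $V_j' \otimes M^{q/p} = V_j'(\kappa q/p)$ is globally generated.

The sheaf $R = \psi_*\lEnd(U)$ on the weighted projective space does not depend on $q$. Choose sufficiently divisible integers $0 < b \leq b'$ and a surjection $\OO(-b)^{\oplus a} \to R$ whose kernel $R'$ has the property that $R'(b')$ is globally generated. On $T$ we compose the surjections
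\[
\OO_T(-b)^{\oplus a a'_j} \to R|_T^{\oplus a'_j} \to R_j.
\]
The kernel $K_j$ is an extension of $\psi_*(\lEnd(U) \otimes V_j')|_T$ by a direct sum of copies of $R'|_T$. The former is a quotient of a direct sum of copies of $R|_T(-\kappa q/p)$. Both are locally free, since $\psi$ is flat over $P$. So we can take $w = \kappa q/p + b'$.
\end{proof}

\begin{lem}
\label{lem:slopes}
Let $G$ be a slope-semistable torsion-free sheaf on $X$ of slope $\mu$. Then all HN slopes of $\Phi G$ lie in $[q\mu - b, q\mu + b]$. In particular,
\[
\Phi(\DD^{\leq 0}_0) \subset \DD^{\leq 0}_{-b}, \qquad \Phi(\DD^{\geq 0}_0) \subset \DD^{\geq 0}_{b}, \qquad \Psi(\DD^{\leq 0}_{b}) \subset \DD^{\leq 0}_0, \qquad \Psi'(\DD^{\geq 0}_{-b}) \subset \DD^{\geq 0}_0.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:chern}, the functor $\Phi$ multiplies slopes by $q$. Let $A \subset \Phi G$ be the first HN factor, and let $\bar{A} \neq 0$ be the image of the adjoint map $\Psi A \to G$. Then $\Phi\bar{A}$ is a quotient of $\Phi\Psi A$. By Lemma \ref{lem:adjoint}, the latter is filtered by quotients of direct sums of copies of $A(-b)$. Hence $\mu(A) - b \leq q\mu(\bar{A}) \leq q\mu$.

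Let $\Phi G \to Q$ be the last HN factor, and let $\bar{Q} \neq 0$ be the image of $G \to \Psi'Q$. Then $\Phi\bar{Q}$ is a subsheaf of $\Phi\Psi'Q$, which is filtered by subsheaves of direct sums of copies of $Q(b)$. Hence $\mu(Q) + b \geq q\mu(\bar{Q}) \geq q\mu$. This proves the first claim and the first two inclusions. The other two follow by adjunction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bogomolov}]
Let $G$ be as in Lemma \ref{lem:slopes}. The Bogomolov inequality on $T$, applied to the HN factors of $\Phi G$, gives $2 v_2^{q\mu}(\Phi G) \leq b^2 v_0(\Phi G)$. By Lemma \ref{lem:chern} this means $2q^2 v_2^{\mu}(G) \leq (b^2 - 2\sigma) v_0(G)$. Letting $q \to \infty$, we get $v_2^{\mu}(G) \leq 0$, that is, $\Delta(G) \geq 0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:charp}]
After replacing $B$ by $B + \beta_0 H$, we may assume $\beta_0 = 0$. On $T$ we use the parameter $\alpha > 0$ given by $\alpha^2 = q^2\alpha_0^2 + 2\sigma$, and we drop it from the notation. By Lemma \ref{lem:chern},
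\begin{equation}
\label{eq:n}
n_0(\Phi A) = \lambda q^2\, n_{\alpha_0,0}(A) \qquad \text{for all } A \in \Db(X).
\end{equation}
Since $\alpha_0 > \kappa/p$, we have $\alpha \geq \max\{w, 2b\}$ for $q \gg 0$. Let $N = \Phi E$. By Lemma \ref{lem:slopes} it lies in $\DD^{\leq 0}_{-b} \cap \DD^{\geq 0}_b$. The functions $n_{\pm 2b}$ take values in a discrete subgroup of $\Q$, so the suprema $h^+_{2b}(N)$ and $h^-_{-2b}(N)$ are attained by Lemma \ref{lem:subadditive}.

\begin{enumerate}
\item \emph{The object $N$ is $2b$-negative.} Choose a cut $A \to N \to Q$ at $2b$ with $n_{2b}(A)$ maximal. Then $A$ lies in $\Coh^{2b}(T)$, and it is $2b$-positive by maximality. We have to show $n_{2b}(A) \leq 0$.

The object $A(-b)$ is $b$-positive, hence $0$-positive by Lemma \ref{lem:monotone}. Tensoring with a globally generated vector bundle preserves $\DD^{\leq 0}_{\beta}$, so $A \otimes K_j \in \DD^{\leq 0}_{2b-w}$. By Lemma \ref{lem:wide} (i), $A \otimes K_j[1]$ is $0$-positive. Now \eqref{eq:R} shows that each $A \otimes R_j$ is $0$-positive, and therefore so is $\Phi\Psi A$.

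We have $\Psi A \in \DD^{\leq 0}_0$. Let $\bar{A} \subset E$ be the image of $\HH^0_0(\Psi A) \to E$ in $\Coh^0(X)$. There is a triangle $C \to \Psi A \to \bar{A}$ with $C \in \DD^{\leq 0}_0$. Since $\Phi C \in \DD^{\leq 0}_{-b}$, the object $\Phi C[1]$ is $0$-positive, and hence so is $\Phi\bar{A}$. Semistability of $E$ and \eqref{eq:n} give
\[
h^+_0(\Phi\bar{A}) = n_0(\Phi\bar{A}) \leq 0.
\]
The morphism $A \to N$ factors through $\Phi\bar{A}$. The cone of $A \to \Phi\bar{A}$ is an extension of $Q$ by $\Phi(E/\bar{A})[-1]$, so it lies in $\DD^{\geq 0}_{2b}$. Lemma \ref{lem:wide} (ii) gives $n_0(A) \leq 0$. Finally, $\HH^{-1}(A) \subset \HH^{-1}(N)$ lies in $\FF_b$, and $\HH^0(A) \in \TT_{2b}$. So $v_1^b(A) \geq 0$, and $n_{2b}(A) = n_0(A) - 2b\, v_1^b(A) \leq 0$.

\item \emph{The object $N$ is $(-2b)$-positive.} Choose a cut $A \to N \to Q$ at $-2b$ with $n_{-2b}(Q)$ minimal. Then $Q \in \Coh^{-2b}(T)$ is $(-2b)$-negative. We have to show $n_{-2b}(Q) \geq 0$.

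The object $Q(b)$ is $0$-negative. Tensoring with a subbundle of a trivial bundle preserves $\DD^{\geq 0}_{\beta}$, so $Q \otimes K_j^{\vee} \in \DD^{\geq 0}_{w-2b}$. By Lemma \ref{lem:wide} (i) and the dual of \eqref{eq:R}, each $Q \otimes R_j^{\vee}$ is $0$-negative, and therefore so is $\Phi\Psi'Q$.

We have $\Psi'Q \in \DD^{\geq 0}_0$. Let $\bar{Q}$ be the image and $\bar{A}$ the kernel of $E \to \HH^0_0(\Psi'Q)$. The cone $C$ of $\bar{Q} \to \Psi'Q$ lies in $\DD^{\geq 0}_0$. So $\Phi C[-1]$ is $0$-negative, and hence so is $\Phi\bar{Q}$. The morphism $N \to Q$ factors through $\Phi\bar{Q}$. The fiber $A'$ of $\Phi\bar{Q} \to Q$ is an extension of $\Phi\bar{A}[1]$ by $A$, so it lies in $\DD^{\leq 0}_{-2b}$. Lemma \ref{lem:wide} (ii) gives $n_0(A') \leq 0$. Together with semistability of $E$ this shows
\[
n_0(Q) \geq n_0(\Phi\bar{Q}) \geq 0.
\]
Finally, $\HH^0(Q)$ is a quotient of $\HH^0(N) \in \TT_{-b}$, and $\HH^{-1}(Q) \in \FF_{-2b}$. So $n_{-2b}(Q) = n_0(Q) + 2b\, v_1^{-b}(Q) \geq 0$.

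\item \emph{Conclusion.} All HN slopes of the sheaf $\HH^{-1}(E)$ are strictly negative, since otherwise $E$ has a non-zero subobject of infinite slope. So Lemma \ref{lem:slopes} shows $N \in \Coh^{-2b}(T)$ for $q \gg 0$. If $G$ is a sheaf of finite length on $T$, then $\Psi G$ has finite length, and $\Hom(G,N) = \Hom(\Psi G, E) = 0$. By Theorem \ref{thm:p3} and Lemma \ref{lem:thickening} we can apply Proposition \ref{prop:cover}, and we get
\[
f_{-2b}(N) \leq 4b\, n_{-2b}(N).
\]
By Lemma \ref{lem:chern}, the left side is $\lambda q^3 f_{\alpha_0,0}(E) + O(q^2)$ and the right side is $O(q^2)$. Letting $q \to \infty$ gives $f_{\alpha_0,0}(E) \leq 0$. \qedhere
\end{enumerate}
\end{proof}

\section{Main theorem}
\label{sec:main}

We now return to the complex numbers.

\begin{thm}
\label{thm:main}
Let $Z$ be a complex projective homogeneous variety of dimension $c+3$, and let $H$ be an ample divisor on $Z$. Let $X = D_1 \cap \dots \cap D_c$ be a smooth complete intersection threefold, where each $D_i$ is numerically a positive multiple of $H$. Then for all $B \in \NS(X)_{\Q}$, $\alpha > 0$ and $\beta \in \R$, every $\nu_{\alpha,\beta}$-semistable object $E$ on $X$ satisfies
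\[
\alpha^2 \Delta(E) + 4 \big(H \cdot \ch_2^{B+\beta H}(E)\big)^2 - 6 \big(H^2 \cdot \ch_1^{B+\beta H}(E)\big) \ch_3^{B+\beta H}(E) \geq 0.
\]
\end{thm}

\begin{proof}
By Sommese's Lefschetz theorem \cite[Theorem 7.1.1]{Laz04}, the restriction $H^2(Z,\Z) \to H^2(X,\Z)$ is an isomorphism of Hodge structures. So $B$ is the restriction of a $\Q$-divisor on $Z$. Since $Z$ is homogeneous, $T_Z$ is globally generated. Fix a sequence \eqref{eq:tangent} and an integer $\kappa$ such that $M = \OO(\kappa H)$ and $K \otimes M$ are globally generated.

By Lemma \ref{lem:small_alpha} it suffices to show $f_{\alpha,\beta}(E) \leq 0$ when $E$ is $\nu_{\alpha,\beta}$-semistable of slope zero. Passing to Jordan--H\"older factors, we may assume that $E$ is stable. Rational points are dense on the curve $n_{\alpha,\beta}(E) = 0$. Indeed, for $v_0(E) = 0$ it is a rational vertical line, and otherwise it is the conic \eqref{eq:hyperbola}. Since stability is open and $f_{\alpha,\beta}(E)$ is continuous, we may assume that $\alpha$ and $\beta$ are rational.

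Spread out $Z$, $H$, $B$, the $D_i$, the sequence \eqref{eq:tangent} and $E$ over the spectrum $S$ of a finitely generated subring of $\C$. After shrinking $S$, it is smooth over $\Z$, and the geometric fibers over closed points satisfy the hypotheses of Section \ref{sec:frobenius} with the same $\kappa$. By Proposition \ref{prop:bogomolov}, the Bogomolov inequality holds on these fibers of the family of threefolds. It then holds on all geometric fibers, because a slope-semistable sheaf on any of them specializes to a slope-semistable sheaf over a closed point.

By Theorem \ref{thm:families}, the complex $E$ stays $\nu_{\alpha,\beta}$-semistable over a non-empty open subset of $S$. This subset contains a closed point of residue characteristic $p > \kappa/\alpha$. The class $v(E)$ is constant in the family, so Proposition \ref{prop:charp} at this point gives $f_{\alpha,\beta}(E) \leq 0$.
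\end{proof}

\begin{cor}
\label{cor:cyclic}
Let $X$ be a smooth complex projective threefold such that the BMT inequality holds for $(X,H,B)$. Let $\tau\colon Y \to X$ be a cyclic cover branched along a smooth divisor that is numerically proportional to $H$. Then the BMT inequality holds for $(Y, \tau^*H, \tau^*B)$.
\end{cor}

Here a cyclic cover means a hypersurface $y^m = g$ in the total space of a line bundle $L$, where $g \in H^0(L^m)$. In particular, the corollary applies to iterated covers of this kind over the threefolds of Theorem \ref{thm:main}.

\begin{proof}
Write $L \equiv sH$. Condition (i) of Proposition \ref{prop:cover} holds since $\tau$ is a finite Galois cover. Let $\zeta$ be a primitive $m$-th root of unity. The fiber product $Y \times_X Y$ is the divisor $\prod_{k=0}^{m-1} (y' - \zeta^k y) = 0$ in the total space of $\tau^*L$. The ideals generated by the partial products give a filtration of $\tau^*\tau_*$. Its quotients are the functors $\gamma_k^*(-) \otimes \tau^*L^{-k}$, where the $\gamma_k$ are the deck transformations. So condition (ii) holds with $s_k = ks$.

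Let $N$ be $\nu_{\alpha,\beta}$-semistable of slope zero on $Y$. Proposition \ref{prop:cover} with $\beta_- = \beta_+ = \beta$ gives $f_{\alpha,\beta}(N) \leq 0$. So $Y$ satisfies $(W_{\alpha})$ for all $\alpha > 0$, and Lemma \ref{lem:small_alpha} finishes the proof.
\end{proof}

\end{document}
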